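# Density corrections to the Boltzmann equation for hard spheres: the Choh–Uhlenbeck operator and the Dorfman–Cohen logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We expand the one-particle distribution of a gas of hard spheres of diameter $\varepsilon$ beyond the Boltzmann–Grad limit, for short times as in Lanford's theorem. In dimension three it equals $f+\varepsilon f_1+\varepsilon^2\log(1/\varepsilon)f_*+O(\varepsilon^2)$ at positive times. Here $f$ solves the Boltzmann equation, and the source of $f_1$ contains the ternary collision operator of Choh and Uhlenbeck. In dimension two it equals $f+\varepsilon\log(1/\varepsilon)f_*+O(\varepsilon)$. The logarithmic terms are generated by explicit ring operators, which we prove to be nonzero. This derives a binary–ternary kinetic equation from ordinary hard-sphere dynamics, gives the sharp rate in Lanford's theorem, and proves that the expansion in powers of the density breaks down at the predicted order.

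## 1. Introduction

The Boltzmann equation describes a gas in the limit of zero volume fraction. The search for the next terms, which involve three or more particles, goes back to Enskog and Bogoliubov. In the Boltzmann–Grad scaling the volume fraction is proportional to the diameter $\varepsilon$, so the problem is to expand the one-particle distribution in $\varepsilon$.

**Physical predictions.** Bogoliubov [6] proposed an expansion of the collision operator in powers of the density. Choh and Uhlenbeck [9] computed its first correction, a ternary operator built from the dynamics of three isolated particles. Dorfman and Cohen [14], Kawasaki and Oppenheim [18] and others then argued that the expansion fails: the three-body term should diverge logarithmically in dimension two, and the four-body term in dimension three. The resulting logarithms in transport coefficients were evaluated in [17, 21]. See [15] for the history. These calculations treat individual terms of a formal series and do not control the remainder.

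**Previous theorems.** Ampatzoglou and Pavlović [1], motivated by this problem, derived a ternary Boltzmann equation. They later derived binary–ternary and, with Warner, higher-order equations [2, 3]. In these models a multi-particle collision law is added to the dynamics and scaled so that it acts at leading order.

For ordinary hard spheres, Lanford [19] derived the leading term for short times. Gallagher, Saint-Raymond and Texier [16] obtained every rate $\varepsilon^\alpha$ with $\alpha<(d-1)/(d+1)$. Pulvirenti and Simonella [20] compared the gas with the Boltzmann–Enskog equation up to a small power of $\varepsilon$. Recollision bounds of size $\varepsilon|\log\varepsilon|^C$ appear in [4], and fluctuations and large deviations are described in [5]. Denlinger [13] proved that the error cannot be much smaller than $\varepsilon$. Deng, Hani and Ma [10] extended Lanford's theorem to the lifespan of the Boltzmann solution with an error $\varepsilon^\theta$, and [12] treats short-range potentials. To my knowledge, no earlier theorem identifies the first correction to the one-particle distribution out of equilibrium, or establishes either logarithm for the gas itself.

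**What is new.** Theorem 1 identifies every term larger than $\varepsilon^{d-1}$, the inverse of the number of particles, for $d=2,3$. The remainder is bounded pointwise. Theorem 2 shows that the new operators do not vanish. The time interval is short. I do not prove the expansion on the long intervals of [10].

**Method.** As in [20], we compare the two-particle correlation with two independent collision trees. Changing the relative velocity of their roots boosts one tree rigidly with respect to the other, whatever recollisions occur inside each. This gives an exact formula for their first contact, with a factor $\varepsilon^{d-1}\tau^{-d}$, where $\tau$ is the time of contact. The same factor is behind the physicists' phase-space estimates, and appears for pairs of collisions in [11]. Here it is applied to entire trees, without logarithmic loss.

## 2. Setting and results

### 2.1 The gas

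Let $d\in\{2,3\}$. Let $f_0\ge0$ be an integrable $C^2$ function on $\mathbb R^{2d}$ with
$$|\partial^\alpha_{x,v}f_0|\le Me^{-\beta|v|^2}\qquad(|\alpha|\le2).$$
Put $\mu=\varepsilon^{1-d}$. Spheres of diameter $\varepsilon$ move in $\mathbb R^d$ and collide elastically. Their initial law is grand canonical, with density proportional to
$$\frac{\mu^N}{N!}\prod_{i\le N}f_0(x_i,v_i)\prod_{i<j}\mathbf 1\{|x_i-x_j|>\varepsilon\}.$$
Let $F_k(t)$ be the $k$-point correlation function divided by $\mu^k$. We use its everywhere defined version (3.1).

Write $\ell=\log(1/\varepsilon)$ and $D=\partial_t+v\cdot\nabla_x$. Equations involving $D$ are understood in integrated form along free trajectories. On $[0,T]\times\mathbb R^{2d}$:

- $g=O(\eta)$ means $|g|\le C\eta\, e^{-c|v|^2}$;
- $g=O_1(\eta)$ means $|g|\le\phi(t)e^{-c|v|^2}$ for some $\phi$ with $\int_0^T\phi\le C\eta$.

The positive constants $C,c,\gamma$ may change from line to line and do not depend on $\varepsilon$.

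### 2.2 Histories

The variable $s$ denotes backward time, so a free particle moves from $x$ to $x-sv$. A *node* is a triple $(\sigma,\omega,u)\in\{\pm\}\times S^{d-1}\times\mathbb R^d$. Applied to a *parent* $(x,v)$, it changes the parent's velocity to
$$v'=v+\mathbf 1_{\sigma=+}(\omega\cdot u)_-\,\omega$$
and creates a *child* $(x+\varepsilon\omega,v'+u)$. Here $a_\pm=\max(\pm a,0)$. The node is *real* if $\sigma=+$ and *virtual* if $\sigma=-$. Nodes carry the signed measure
$$d\lambda=\sigma\,(\omega\cdot u)_-\,d\omega\,du,$$
which includes the sum over $\sigma$. Since $\omega\cdot u<0$, parent and child separate as $s$ increases. Set
$$Q^\varepsilon(g,h)=\int g(x,v')h(x+\varepsilon\omega,v'+u)\,d\lambda,\qquad Q'(g,h)=\int g(x,v')\,\omega\cdot\nabla_xh(x,v'+u)\,d\lambda .$$
Then $Q=Q^0$ is Boltzmann's operator. Let $f$ solve $Df=Q(f,f)$ with datum $f_0$, and put $\mathcal Lh=Q(f,h)+Q(h,f)$.

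A *history* with $m$ nodes, issued from $k$ particles, consists of times $0<s_1<\dots<s_m$, parents $a_j\le k+j-1$ and nodes $(\sigma_j,\omega_j,u_j)$. Its measure is $dW_m=\prod_j ds_j\,d\lambda_j$, including the sum over parents.

We often begin by applying a *top node* $(\sigma_0,\omega_0,u)$ at $s=0$ to a single particle, the *root*. The top node is not counted in $m$. Its parent and child, with their later descendants, form two *families* $A$ and $B$ respectively.

### 2.3 The operators

**The Choh–Uhlenbeck operator** ($d=3$). Take diameter $1$ and a root at rest at the origin. Apply a top node, and one more node at a time $s\in(0,\infty)$. Let $p=(p_1,p_2,p_3)$ be the resulting velocities. Put $\chi=0$ if two spheres now overlap. Otherwise put $\chi=1$, run the three-sphere dynamics backward, and let $p^{\rm in}$ be the velocities after all collisions. Define
$$K(h)(v)=\int\Big[\chi\prod_{l=1}^3h(v+p_l^{\rm in})-\prod_{l=1}^3h(v+p_l)\Big]\,d\lambda_0\,dW_1 .\tag{2.1}$$
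This is the hard-sphere form of the operator of [6, 9]: true three-body dynamics minus two successive binary collisions. By Lemma 6.1, it converges absolutely when $h$ has a Gaussian bound.

**Rings.** Take diameter $0$, free motion between nodes, and a root at rest at the origin. Apply a top node, then $m$ nodes at times $0<\theta_1<\dots<\theta_m<1$. Choose $i\in A$ and $j\in B$. Changing $u$ boosts $B$ relative to $A$, so exactly one value of $u$ puts $i$ and $j$ at the same point at time $1$. Give $u$ that value.

Let $\xi_l,p_l$ be the positions and velocities at time $1$. For $\nu\in S^{d-1}$, let $p^*$ be obtained from $p$ by an elastic collision of $i$ and $j$ with normal $\nu$.

A *ring* $\zeta$ is the list of all these parameters except $u$, with $\omega_k\cdot u_k<0$ for $k\ge1$. Let $d\zeta$ be the product of the Lebesgue, surface and counting measures, and set
$$\Phi(\zeta)=\sigma_0(\omega_0\cdot u)_-\,\big(\nu\cdot(p_j-p_i)\big)_+\prod_{k=1}^m\sigma_k(\omega_k\cdot u_k)_- .\tag{2.2}$$
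For $0\le r\le t$, define the following function of $(t,x,v)$:
$$R_m(r)=\int\Big[\prod_l f(t-r,x-rv+r\xi_l,v+p^*_l)-\prod_l f(t-r,x-rv+r\xi_l,v+p_l)\Big]\Phi\,d\zeta .\tag{2.3}$$
Thus $R_1(0)$ and $R_2(0)$ are a ternary and a quaternary collision operator acting on $f(t,x,\cdot)$. The $r$-derivative $R_1'(0)$ also involves $\partial_tf$ and $\nabla_xf$ at $(t,x)$. Put
$$\Gamma=R_1(0)\quad(d=2),\qquad \Gamma=R_2(0)+R_1'(0)\quad(d=3).$$

### 2.4 Results

**Theorem 1.** *There is $T=T(M,\beta)>0$ such that the following hold as $\varepsilon\to0$.*

*(a) If $d=2$, then*
$$F_1=f+\varepsilon\ell f_*+O(\varepsilon),$$
*where $Df_*=\mathcal Lf_*+\Gamma$ and $f_*|_{t=0}=0$.*

*(b) If $d=3$, then*
$$F_1=f+\varepsilon f_1+\varepsilon^2\ell f_*-\varepsilon^2\log(t+\varepsilon)\,R_1(0)+O(\varepsilon^2),$$
*where, with $\rho_0=\int f_0\,dv$,*
$$\begin{aligned}Df_1&=\mathcal Lf_1+Q'(f,f)+K(f),& f_1|_{t=0}&=-\tfrac{4\pi}3\rho_0f_0,\\ Df_*&=\mathcal Lf_*+\Gamma,& f_*|_{t=0}&=-R_1(0)|_{t=0}.\end{aligned}$$

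*(c) If $d=3$, then $F_1$ satisfies the Choh–Uhlenbeck equation in the form*
$$DF_1=Q^\varepsilon(F_1,F_1)+\varepsilon K(F_1)+O_1(\varepsilon^2\ell).$$

The term containing $\log(t+\varepsilon)$ is an initial layer. It is $O(\varepsilon^2)$ when $t$ is bounded away from zero.

**Theorem 2.** *(a) In both dimensions there is $0\le f_0\in C_c^\infty$ for which $\Gamma\not\equiv0$, and hence $f_*\not\equiv0$.*

*(b) The operator $K$ is not a linear combination of Enskog's correction $h\mapsto(\int h)\,Q(h,h)$ and the ternary operator $Q_3$ of [1]. In particular $K\ne0$.*

The optimal rate in Lanford's theorem is therefore $\varepsilon$ for spheres and $\varepsilon\log(1/\varepsilon)$ for disks. In general, $F_1$ has no expansion in powers of $\varepsilon$ through order $\varepsilon^{d-1}$.

Two facts about hard spheres are used without proof. One is the series (3.1). The other is that the number of collisions of three spheres in $\mathbb R^3$ is bounded by an absolute constant [7].

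## 3. Preliminaries

### 3.1 The series

The iterated BBGKY hierarchy reads
$$F_k(t,Z)=\sum_{n\ge0}\int_{s_n<t}F_{k+n}(0,Z(t))\,dW_n .\tag{3.1}$$
Here $Z(s)$ starts from $Z$ and follows the backward hard-sphere flow between nodes. A history is *killed*, and contributes zero, once two spheres overlap or the flow becomes undefined through a multiple collision or an accumulation of collisions. Formula (3.1) holds for almost every $Z$ [8, 20, 22]. We take it as the definition of $F_k$ for every $Z$.

If a history is stopped at a time $s$ determined by its past, the sum over its continuations is the correlation function at $(t-s,Z(s))$. This follows from Fubini's theorem. With diameter zero, free motion and data $f_0^{\otimes(k+n)}$, the same series gives $f^{\otimes k}$.

Let $E=\sum|v_l|^2$, and let $E_j$ be its value after node $j$. At a node, put $w=v+u$ if $\sigma=-$, and $w=v+u-2(\omega\cdot u)\omega$ if $\sigma=+$. Then
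$$|d\lambda|=|\omega\cdot(w-v)|\,d\omega\,dw,\qquad E_j=E_{j-1}+|w_j|^2 .$$
For any $c>0$ there is $C\ge1$ such that
$$d\pi_j=\frac{e^{-c|w_j|^2}\,|d\lambda_j|}{C(k+j+E_{j-1})},$$
summed over parents, has mass at most one given the past. Using $y^n\le n!\,c^{-n}e^{cy}$ with $y=k+n+E_n$, we get
$$e^{-3cE_n}|dW_n|\le C^{k+n}\,n!\;e^{-cE_n}\,ds_1\cdots ds_n\;d\pi_1\cdots d\pi_n .\tag{3.2}$$
The time simplex has volume $t^n/n!$. Hence, for small $T$,
$$|F_k(t,Z)|+|f^{\otimes k}(t,Z)|\le C^ke^{-cE(Z)}\qquad(t\le T).\tag{3.3}$$
We shall decrease $T\le1$ finitely many times to make series $\sum (CT)^n$ converge. The constants in these series do not increase when $T$ decreases.

In the series for $f(t,x,v)$, each final particle has the form $(x-tv+\xi,v+p)$, where $\xi$, $p$ and $dW_n$ are independent of $(x,v)$. We may therefore differentiate twice under the integral. Together with the Boltzmann equation, this shows that $f$ is $C^2$ in $(t,x,v)$, with all derivatives of order at most two being $O(1)$.

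For $m\le2$ write $|\zeta|^2=\sum_{k=1}^m|u_k|^2$. If the root has velocity $v$, then $E_m\ge|v|^2$ and $E_m\ge|u_k|^2/2$, so
$$e^{-cE_m}\le e^{-c'|v|^2-c'|\zeta|^2}.\tag{3.4}$$
Thus (2.3) converges, and
$$R_m(r)=R_m(0)+rR_m'(0)+O(r^2).\tag{3.5}$$
The functions $R_m(0)$, $R_m'(0)$ and their first derivatives in $(t,x)$ are $O(1)$.

### 3.2 The initial state

For a nonoverlapping configuration, $F_k(0,Z)=f_0^{\otimes k}(Z)P(U)$. Here $U$ is the union of the balls of radius $\varepsilon$ about the $k$ centres, and $P(U)$ is the probability that the initial gas has no centre in $U$. We have $F_k(0)\le f_0^{\otimes k}$ and $\mu|U|\le Ck\varepsilon$. The first two Bonferroni inequalities give, in turn,
$$0\le1-P(U)\le Ck\varepsilon,\qquad \Big|P(U)-1+\mu\int_U\rho_0\Big|\le Ck^2\varepsilon^2 .\tag{3.6}$$
In particular $F_1(0)=f_0+O(\varepsilon)$. For $d=3$, we have $F_1(0)=f_0-\frac{4\pi}3\varepsilon\rho_0f_0+O(\varepsilon^2)$.

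For a configuration divided into two families, set
$$G(t,Z)=F_{|A|+|B|}(t,Z)-F_{|A|}(t,Z_A)F_{|B|}(t,Z_B).$$
If there is no overlap, (3.6) gives
$$|G(0,Z)|\le C^ke^{-\beta E}\big(\varepsilon^2+\varepsilon\,\mathbf 1\{|x_i-x_j|\le2\varepsilon\text{ for some }i\in A,\ j\in B\}\big).\tag{3.7}$$

### 3.3 Stability

**Lemma 3.1.** *Let $g_1,g_2=O(1)$, $h_0=O(\eta)$ and $\psi=O_1(\eta)$. The equation*
$$Dh=Q^\varepsilon(h,g_1)+Q^\varepsilon(g_2,h)+\psi,\qquad h|_{t=0}=h_0,$$
*has a unique solution with a Gaussian bound. It satisfies $h=O(\eta)$, uniformly in $\varepsilon\ge0$.*

*Proof.* Choose $c$ small enough for all the given bounds, and let
$$\Pi(t,v)=\exp\big(Lt-c(1-t/(2T))|v|^2\big).$$
By energy conservation, the two collision terms are bounded by $C(1+|v|)\Pi\sup|h/\Pi|$. For large $L$ we have $\partial_t\Pi\ge2C(1+|v|)\Pi$. The Duhamel operator then has norm at most $1/2$ for the norm $\sup|h/\Pi|$. ∎

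### 3.4 Factorization at short distances

Call $Z$ *good* if $|x_a-x_b-s(v_a-v_b)|>\varepsilon$ for all $a\ne b$ and $s>0$. Its particles may be in contact at $s=0$. Put
$$\kappa=\frac{d-1}2,\qquad H(Z)=1+\sum_{a<b}|v_a-v_b|^{-\kappa}.$$

**Lemma 3.2.** *For $k\le4$, $t\le T$ and good $Z$,*
$$|F_k(t,Z)-f^{\otimes k}(t,Z)|\le C\varepsilon^\kappa H(Z)e^{-cE(Z)}.$$

*Proof.* The two series have the same measures $dW_n$. Let $Z_j$ be the hard-sphere configuration just after node $j$. If all $Z_j$ are good, the two histories have equal velocities, and their positions differ by at most $n\varepsilon$. By (3.2) and (3.6), such histories contribute at most $C\varepsilon e^{-cE(Z)}$ to the difference.

Stop every other history at the first $n$ for which $Z_n$ is not good. By (3.2) and (3.3), the contribution to either series is at most
$$\sum_{n\ge1}C^nn!\sum_{R\ge1,\ R^2\ge E(Z)}e^{-cR^2}I_{n,R}.$$
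Here $R$ runs over the integers, and $I_{n,R}$ is the $ds\,d\pi$ measure of the histories stopped at $n$ with $E_n\le R^2$. It suffices to prove
$$I_{n,R}\le C(nR)^C\varepsilon^\kappa H(Z)\frac{T^{n-1}}{(n-1)!}.\tag{3.8}$$

At a node with parent $a$, write $w-v_a=r\omega+Y$ with $Y\perp\omega$. Then $|d\lambda|=|r|\,dr\,dY\,d\omega$. A virtual node produces one new velocity, $w$. A real node produces two, $v_a+r\omega$ and $v_a+Y$. The image of $dr\,d\omega$ under $r\omega$ is a multiple of $|p|^{1-d}dp$, and that of $dY\,d\omega$ under $Y$ is a multiple of $|p|^{-1}dp$. So, at energy at most $R^2$, each new velocity $p$ has density at most
$$CR^2|p-v_a|^{-1}.\tag{3.9}$$

Suppose that $Z_{n-1}$ is good and $Z_n$ is not. Then there are an old particle $b\ne a$, a new velocity $p$ and a time $s>0$ such that
$$|y-s(p-v_b)|\le2\varepsilon,\qquad y=x_a(s_n)-x_b(s_n).$$
This confines $p$ to a cylinder of radius $CR\min(1,\varepsilon/|y|)$. The integral of $|p-v_a|^{-1}$ over $|p|\le R$ along a line at distance $r$ from $v_a$ is at most $C(R/r)^{1/2}$. By (3.9), the cylinder therefore has measure at most
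$$CR^C\min(1,\varepsilon/|y|)^{d-3/2}.$$
As $s_n$ varies, $y$ moves on a line with speed $|v_a-v_b|$. Integration in $s_n$ gives $CR^C(\varepsilon/|v_a-v_b|)^\kappa$ in both dimensions. Thus the last node and its time contribute at most $CR^C\varepsilon^\kappa H(Z_{n-1})$.

Finally, since $1+\kappa<d$, (3.9) gives
$$\int H(Z_j)\mathbf 1\{E_j\le R^2\}\,d\pi_j\le H(Z_{j-1})+C(nR)^C$$
whenever $Z_{j-1}$ is good. For the parent–child pair we use directly that its relative velocity is $u_j$. Iterating this inequality and integrating the other times proves (3.8). ∎

## 4. The first-contact formula

Stopping (3.1) at its first node gives the exact equation
$$DF_1=Q^\varepsilon(F_1,F_1)+S,\qquad S=\int(F_2-F_1\otimes F_1)(t,Z(0))\,d\lambda_0,\tag{4.1}$$
where $Z(0)$ is the pair produced from $(x,v)$ by a top node.

Multiply the two series for $F_1$ and order their node times jointly. The product is an integral against $dW_m$ over *decoupled* histories. In these, each family follows its own hard-sphere dynamics and ignores the other.

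Let $\tau$ be the first time $s>0$ at which a particle of $A$ is within distance $\varepsilon$ of a particle of $B$. We speak of an *overlap* if this happens at the creation of a particle, and of a *contact* otherwise. Since the first two particles separate, at least one node occurs by time $\tau$.

The histories for $F_2$ and $F_1\otimes F_1$ agree until $\tau$. Stopping both at $\min(\tau,t)$ gives $S=S_{\rm in}+\sum_{m\ge1}S_m$, where
$$\begin{aligned}S_m&=\int\mathbf 1\{s_m\le\tau<t\}\,G(t-\tau,Z(\tau))\,d\lambda_0\,dW_m,\\ S_{\rm in}&=\sum_{m\ge0}\int\mathbf 1\{s_m<t\le\tau\}\,G(0,Z(t))\,d\lambda_0\,dW_m .\end{aligned}\tag{4.2}$$

### 4.1 Boosting a family

Fix all parameters except the top velocity $u$. The node rule and the hard-sphere flow commute with Galilean transformations. Changing $u$ therefore boosts each family rigidly, and does not affect its internal collisions or its killing time. For $i\in A$, $j\in B$ and $s\ge s_m$,
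$$x_j(s)-x_i(s)=q_{ij}(s)-su,\tag{4.3}$$
where $q_{ij}$ is piecewise affine and independent of $u$.

A contact with $x_j(\tau)-x_i(\tau)=\varepsilon\nu$ requires $u=(q_{ij}(\tau)-\varepsilon\nu)/\tau$. We have $\partial_\tau u=-(v_j-v_i)/\tau$, and $\nu\cdot(v_j-v_i)\ge0$ at a first contact. The area formula gives
$$du=\varepsilon^{d-1}\tau^{-d}\big(\nu\cdot(v_j-v_i)\big)_+\,d\tau\,d\nu .\tag{4.4}$$
The parametrization is one-to-one when restricted to first contacts, with ties between pairs broken lexicographically. In particular, grazing contacts have measure zero.

Rescale space and time by $\tau$, so that $\theta_k=s_k/\tau$ and the diameter becomes $\delta=\varepsilon/\tau$. The parameters other than $\tau$ now form a ring $\zeta$. Call the decoupled history with parameters $\zeta$, diameter $\delta$ and $u=q_{ij}(1)-\delta\nu$ the *$\delta$-ring*. On the set of contacts, (4.4) becomes
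$$d\lambda_0\,dW_m=\varepsilon^{d-1}\tau^{m-d}\,\Phi_\delta(\zeta)\,d\tau\,d\zeta .\tag{4.5}$$
Here $\Phi_\delta$ is (2.2) evaluated on the $\delta$-ring. It is set to zero unless that history survives to time $1$ and has the prescribed contact as its first.

### 4.2 Bounds uniform in the number of nodes

A change of $u$ by $|h|\le1$ changes each velocity by at most $2$. Hence $E_m(u+h)\le2E_m(u)+8(m+2)$, and
$$\sup_ue^{-cE_m(u)}\le C^{m+1}\int e^{-cE_m(u)/2}\,du .$$
Apply (3.2) at fixed $u$, and use $E_0\ge\max(|v|^2,|u|^2/2)$. At fixed node times we obtain
$$\int\sup_ue^{-cE_m(u)}\,|d\lambda_1|\cdots|d\lambda_m|\le C^{m+1}m!\,e^{-c'|v|^2}.\tag{4.6}$$

By (3.3), $|G|\le C^{m+2}e^{-cE_m}$. The cross sections at the top node and at the contact are at most $(2E_m)^{1/2}$. Split $S_m$ into three parts. Up to a factor $e^{-c|v|^2}$, they satisfy these bounds:
$$\begin{array}{ll}\tau\le\varepsilon:& C^m\varepsilon^m,\\[3pt] \text{overlap, }\tau>\varepsilon:& C^m\varepsilon^d\displaystyle\int_\varepsilon^T\tau^{m-1-d}\,d\tau,\\[8pt] \text{contact, }\tau>\varepsilon:& C^m\varepsilon^{d-1}\displaystyle\int_\varepsilon^T\tau^{m-d}\,d\tau .\end{array}\tag{4.7}$$
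The first follows from (3.2), since $s_m\le\varepsilon$. For the second, $\tau=s_m$, and (4.3) confines $u$ to at most $m+1$ balls of radius $\varepsilon/\tau$. We then apply (4.6) and integrate the earlier times. The third follows from (4.5) and (4.6).

In the same way, the indicator in (3.7) confines $u$ to at most $(m+2)^2$ balls of radius $2\varepsilon/t$. Therefore
$$|S_{\rm in}|\le C\big(\varepsilon^2+\varepsilon\min(1,\varepsilon/t)^d\big)e^{-c|v|^2}.$$
Summing (4.7) for small $T$, we conclude that
$$S_{\rm in}=O_1(\varepsilon^2),\qquad\sum_{m\ge d}S_m=O(\varepsilon^{d-1}).\tag{4.8}$$
It remains to evaluate $S_m$ for $1\le m\le d-1$.

## 5. The logarithmic term

Throughout this section $1\le m\le d-1$. The first lemma turns almost-everywhere statements into power bounds.

**Lemma 5.1.** *Consider a semialgebraic property of $(\zeta,\delta)$. Suppose that, for almost every $\zeta$, it holds for all sufficiently small $\delta>0$. Then, for some $\gamma>0$,*
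$$\int\mathbf 1\{\text{it fails at }(\zeta,\delta)\}\,e^{-c|\zeta|^2}d\zeta\le C\delta^\gamma\qquad(0<\delta\le1).$$

*Proof.* Fix the discrete parameters, and write each unit vector as $y/|y|$ with $y$ in the unit ball. Let $\delta_*(\zeta)\in[0,1]$ be the largest number such that the property holds on $(0,\delta_*)$. By the Tarski–Seidenberg theorem, $\delta_*$ is semialgebraic. Its graph therefore lies in the zero set of a nonzero polynomial $\sum_na_n(\zeta)\delta^n$.

Where $\delta_*>0$ we may divide by a power of $\delta$, so we can assume $a_0\not\equiv0$. Then $|a_0(\zeta)|\le C(1+|\zeta|)^C\delta_*(\zeta)$ almost everywhere. Failure at $\delta$ implies $\delta_*\le\delta$. We conclude by the standard sublevel bound for a nonzero polynomial,
$$\big|\{|\zeta|\le R:\ |a_0|\le\eta\}\big|\le CR^C\eta^\gamma\qquad(R\ge1).\qquad∎$$

### 5.1 Geometry of a ring

The ancestral paths of $i$ and $j$ form two *branches*, running from the top node to the contact. Node $1$ lies on a branch. Node $2$, if present, lies either on a branch or on the particle that left the branch at node $1$.

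For a node $k$ on a branch, let $V_k$ be the velocity of the branch just before the node. The branch continues with velocity $V_k+\Delta_k$. The other particle, called the *side particle*, leaves with velocity $V_k+Y_k$. There are three types of node.

- **Real.** $\Delta_k$ has a density on $\mathbb R^d$. Given $\Delta_k$, the vector $Y_k$ has a density on $\Delta_k^\perp$.
- **Idle:** virtual, and the branch follows the parent. Here $\Delta_k=0$ and $Y_k=u_k$.
- **Switch:** virtual, and the branch follows the child. Here $\Delta_k=u_k$ and $Y_k=0$.

For a real node, $\Delta_k$ and $Y_k$ are the vectors $r\omega$ and $Y$ used for (3.9), in one order or the other.

Put $e_k=1$ on the branch in $B$, and $e_k=-1$ on the branch in $A$. The closing condition gives
$$u=-\sum_ke_k(1-\theta_k)\Delta_k,\qquad p_j-p_i=\sum_ke_k\theta_k\Delta_k .\tag{5.1}$$

The *free $\delta$-ring* is defined like the $\delta$-ring, but with free motion between nodes. Continue it freely after time $1$ in two ways: with and without the collision of $i$ and $j$. Its velocities differ from those of the ring by at most $C\delta$, and its positions by at most $C\delta(1+s)$.

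Call $\zeta$ *$\delta$-clean* if the free $\delta$-ring has the two properties below. In both, a parent and child are exempt at the instant of their node.

1. Up to time $1$, particles of the same family are at distance greater than $\delta$.
2. If $\Phi(\zeta)\ne0$, then in both continuations all pairs are always at distance greater than $\delta$, and all final relative speeds are at least $\delta^{1/2}$. The distance condition is waived for $(i,j)$ at time $1$, and also afterwards in the continuation without collision.

For clean $\zeta$, the $\delta$-ring is free. Since the cross sections are Lipschitz,
$$|\Phi_\delta-\Phi|\le C\delta(1+|\zeta|)^C .\tag{5.2}$$

**Lemma 5.2.** *For $0<\delta\le1$, we have $\int\mathbf 1\{\zeta\text{ is not }\delta\text{-clean}\}\,e^{-c|\zeta|^2}d\zeta\le C\delta^\gamma$.*

*Proof.* Cleanliness is semialgebraic, so by Lemma 5.1 it suffices to show that almost every $\zeta$ is clean for all small $\delta$. We use the following observation.

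$(*)$ Take a world line in space-time and a point not on it. The velocities of the lines through that point which meet the world line, or are parallel to it, form a line in $\mathbb R^d$.

We claim that, almost surely, the pairs concerned by properties 1 and 2 never meet in the ring except at the exempted instants, and have distinct final velocities. Within a family this follows from $(*)$, because each new velocity has a density given the earlier nodes.

Now let $\Phi\ne0$. Then $u\ne0$, so some $\Delta_k$ is nonzero. If exactly one is, the branches form a space-time triangle. If two are, they are almost surely linearly independent, and the branches form a nonplanar quadrilateral. In either case the lines carrying the sides have distinct velocities and meet only at the vertices. The side particle of a switch stays on one of these lines.

Add the remaining lines in the order in which they are created. Each starts at a node or at the contact. By $(*)$, it almost surely neither meets nor is parallel to any earlier line that misses its starting point. Indeed, its velocity has a conditional density:

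- on $\mathbb R^d$, for an idle node or a node off the branches;
- on a plane, for a real node on a branch when $d=3$;
- on the sphere with diameter $[p_i,p_j]$, for $p_i^*$ and $p_j^*$.

The one remaining case is a real node when $d=2$. Then the plane of the triangle contains only velocities in $V_1+\mathbb R\Delta_1$. Since $0\ne Y_1\perp\Delta_1$, the side line is transversal to that plane. This proves the claim.

Fix such a ring. Away from the exempted instants, the relevant distances are at least $c_\zeta(1+s)$. They therefore exceed $\delta$ in the free $\delta$-ring when $\delta$ is small. Near a node, parent and child separate because $\omega\cdot u<0$. Near time $1$, the same argument applies to $(i,j)$ before and after their collision, because $\nu\cdot(p_j-p_i)>0$. When $\Phi\ne0$, these strict inequalities persist for small $\delta$. ∎

### 5.2 Evaluation of $S_{d-1}$

**Proposition 5.3.** $S_{d-1}=\varepsilon^{d-1}\ell\,R_{d-1}(0)+O_1(\varepsilon^{d-1})$.

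*Proof.* For $m=d-1$, the first two parts in (4.7) are $O(\varepsilon^{d-1})$. The third equals
$$\varepsilon^{d-1}\int_{\varepsilon<\tau<t}\frac{d\tau}\tau\int G(t-\tau,Z(\tau))\,\Phi_\delta\,d\zeta .$$
By (3.4), (5.2) and Lemma 5.2, the rings that are not clean or have $\Phi=0$ contribute $O(\delta^\gamma)$ to the inner integral.

For the others, let $Z^*$ be $Z=Z(\tau)$ after the collision of $i$ and $j$. By (3.1), $F_{m+2}$ takes the same value at $Z$ and $Z^*$. The configurations $Z^*$, $Z_A$ and $Z_B$ are good, and satisfy $H\le C\delta^{-\kappa/2}$. Since $\varepsilon\le\delta$, Lemma 3.2 replaces each correlation function by a product of $f$'s, with error at most $C\delta^{\kappa/2}e^{-cE}$. Replacing the $\delta$-ring by the ring costs $C\delta e^{-cE}$.

The inner integral is thus
$$R_m(\tau)+O(\delta^\gamma)=R_m(0)+O\big(\tau+(\varepsilon/\tau)^\gamma\big).$$
The error has a bounded integral against $d\tau/\tau$ on $(\varepsilon,T)$. Finally, $|\log_+(t/\varepsilon)-\ell|\le|\log t|$, which is integrable in $t$. ∎

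## 6. The three-body term in dimension three

Let $d=3$. The term $S_1$ has size $\varepsilon$, and we need it up to $\varepsilon^2$. This requires control of repeated collisions among three spheres.

### 6.1 Moments of a triple collision

Work with diameter $1$. Let $\Omega$ be the parameter space in (2.1). Define $\tau$ as in Section 4, and let $\Omega_o$ and $\Omega_c$ be the sets of overlaps and contacts. The bracket in (2.1) vanishes outside $\Omega_o\cup\Omega_c=\{\tau<\infty\}$. On $\Omega_c$, let $\Theta\ge\tau$ be the time of the last collision of the three spheres.

The quantity $\bar E=\sum_{a<b}|p_a-p_b|^2$ is conserved by collisions and is comparable to $|u|^2+|u_1|^2$. For any $c>0$, put
$$d\mathsf m=e^{-c\bar E}\,|d\lambda_0\,dW_1| .$$

**Lemma 6.1.** *The three-sphere flow is defined almost everywhere on $\Omega_c$, and:*

*(i) $\mathsf m(r\le\tau<\infty)\le C/(1+r)$ for $r\ge0$, and $\int_{\Omega_o}\tau\,d\mathsf m<\infty$;*

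*(ii) $\int_{\{\tau<\infty\}}H(p)\,d\mathsf m+\int_{\Omega_c}H(p^{\rm in})\,d\mathsf m<\infty$;*

*(iii) $\int_{\Omega_c}(\Theta-\tau)\,d\mathsf m<\infty$.*

*Proof.* The set $\{s\le1\}$ has finite measure. For $\tau>1$, (4.5) and (4.3) bound the density of $\tau$ by $C\tau^{-2}$ on $\Omega_c$ and by $C\tau^{-3}$ on $\Omega_o$. This proves (i).

*A shift map.* Let $a$ be the parent at node $1$, let $3$ be its child, and let $b$ be the other particle. For $z\in\Omega_c$, particle $b$ hits some $i\in\{a,3\}$ at time $\tau$. Put $\nu'=x_b-x_i$, $u'=v_b-v_i$ and $s'=\tau-s$.

Define $\mathsf Tz\in\Omega$ as follows. Forget the top node and take node $1$ as the new top node. Record the collision as a real node at time $s'$, with parent $i$ and child $b$. The later motion of $\mathsf Tz$ is that of $z$, up to labels and a Galilean transformation. By (4.4),
$$|d\lambda_0\,dW_1|=\tau^{-3}|\omega_0\cdot u|\,d\tau\,d\omega_0\cdot|\nu'\cdot u'|\,d\nu'\,ds'\,|d\lambda_1| .$$

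Fix node $1$, $s'$ and $\nu'$. Use the frame in which $a$ rests at the origin before node $1$. In that frame $y=x_b(\tau)$ is fixed, and $v_b=\pm u=(\pm\omega_0-y)/\tau$. Hence
$$du'=dv_b=\tau^{-3}|\omega_0\cdot u|\,d\tau\,d\omega_0 .$$
The measure therefore equals $|d\lambda_1|\,ds'\,|\nu'\cdot u'|\,d\nu'\,du'$, which is the measure at $\mathsf Tz$. Moreover, $z$ is determined by $\mathsf Tz$ and the two binary choices $\sigma_0$ and $a$. Thus
$$\mathbf 1_{\mathsf T\Omega_c}\,\mathsf m\le\mathsf T_*(\mathbf 1_{\Omega_c}\mathsf m)\le4\,\mathsf m .\tag{6.1}$$

A first contact is almost never grazing. It is also almost never multiple, since touching both other spheres confines $\nu'$ to a null set. By (6.1), the same holds for all later collisions. The same pair cannot collide twice in succession, so the collisions of $z$ are the first contacts of $z,\mathsf Tz,\mathsf T^2z,\dots$. Their number is bounded [7]. Consequently,
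$$\int_{\Omega_c}H(p^{\rm in})\,d\mathsf m\le C\int_{\mathsf T\Omega_c}H(p)\,d\mathsf m,\qquad \int_{\Omega_c}(\Theta-\tau)\,d\mathsf m\le C\int_{\Omega_c\cap\mathsf T\Omega_c}\tau\,d\mathsf m .\tag{6.2}$$

*Proof of (ii).* At fixed signs and normals, the map $(u,u_1)\mapsto(p_b-p_a,p_3-p_a)$ has unit Jacobian. Therefore
$$\text{under }\mathbf 1_{s\le r}\,\mathsf m,\text{ the relative velocities have density at most }Cre^{-c'\bar E}.\tag{6.3}$$
By (i) and (6.1), the set $\Omega'=\{\tau<\infty\}\cup\mathsf T\Omega_c$ has finite measure, and $\mathsf m(\Omega'\cap\{s>r\})\le C/r$. For $L\ge2$ it follows that
$$\mathsf m(\Omega'\cap\{H(p)>L\})\le C(r^{-1}+rL^{-3}).$$
Taking $r=L^{3/2}$ gives the integrable tail $CL^{-3/2}$. With (6.2), this proves (ii).

*Proof of (iii).* By (6.2) and (4.5), it suffices to bound
$$\int_1^\infty\frac{d\tau}\tau\int\mathbf 1_{\mathsf T\Omega_c}\,|\Phi_\delta|\,e^{-c|\zeta|^2}d\zeta,\qquad\delta=1/\tau .$$
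Rings with $\Phi=0$ contribute at most $C\delta$ to the inner integral. Membership in $\mathsf T\Omega_c$ is a semialgebraic property of $(\zeta,\delta)$. By Lemma 5.1, it is enough to show that almost every ring with $\Phi\ne0$ lies outside $\mathsf T\Omega_c$ for small $\delta$.

Membership requires node $1$ to be real. It also requires that the line through the child's birth point with velocity $w_1$ come within $\delta$ of the root's line $\{x=0\}$ at some time $s\le0$. In the ring, $w_1=V_1+\Delta_1+Y_1$ with $0\ne Y_1\perp\Delta_1$. The child's line is therefore transversal to the plane of the triangle, and meets it only at time $\theta_1>0$.

If $\sigma_0=-$, the root's line lies in that plane. If $\sigma_0=+$, varying $\omega_0$ gives the root's velocity relative to the triangle a density on a sphere, and $(*)$ applies. In both cases, almost surely, the two lines are at distance at least $c_\zeta(1+|s|)$ for all $s\le0$. This persists for small $\delta$, and (iii) follows. ∎

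### 6.2 Evaluation of $S_1$

**Proposition 6.2.** *For $d=3$,*
$$S_1=\varepsilon K(f)+\varepsilon^2\ell\,R_1'(0)-\frac{\varepsilon^2}{t+\varepsilon}R_1(0)+O_1(\varepsilon^2).$$

*Proof.* Rescale the histories in $S_1$ by $\varepsilon$, and let $X_l$ be the positions at time $\tau$ in the root's frame. Then
$$S_1=\varepsilon\int\mathbf 1\{\varepsilon\tau<t\}\,G(t-\varepsilon\tau,Z)\,d\lambda_0\,dW_1,\qquad Z=(x-\varepsilon\tau v+\varepsilon X_l,\ v+p_l)_{l\le3}.$$
The energy $E$ of $Z$ is at least $\max(|v|^2,\bar E/3)$. Errors carrying a factor $e^{-cE}$ can therefore be integrated by Lemma 6.1. Define
$$J(r,X)=\chi\prod_lf(t-r,x-rv+X_l,v+p_l^{\rm in})-\prod_lf(t-r,x-rv+X_l,v+p_l).$$

*Step 1: replacing $G$ by $J$.* Both families are good, so Lemma 3.2 applies to the product term in $G$. On $\Omega_o$, the term $F_3$ vanishes.

On $\Omega_c$, suppose first that $\varepsilon\Theta<t$. Stop the series for $F_3$ at its first node, or at the last collision of the three spheres if that comes earlier. By (3.3),
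$$|F_3(t-\varepsilon\tau,Z)-F_3(t-\varepsilon\Theta,Z')|\le C\varepsilon(\Theta-\tau)e^{-cE},$$
where $Z'$ is the configuration after that collision. It is good and has velocities $v+p^{\rm in}$. Lemma 3.2 and the Lipschitz bounds on $f$ now give
$$|G-J(\varepsilon\tau,\varepsilon X)|\le C\varepsilon\big(H(p)+H(p^{\rm in})+\Theta-\tau\big)e^{-cE}.$$
The remaining times, $\varepsilon\tau<t\le\varepsilon\Theta$, form an interval of length $\varepsilon(\Theta-\tau)$. There we use the bound $Ce^{-cE}$. Since $K(f)=\int J(0,0)\,d\lambda_0\,dW_1$, Lemma 6.1 yields
$$S_1-\varepsilon K(f)=\varepsilon\int_{\{\tau<\infty\}}\Psi\,d\lambda_0\,dW_1+O_1(\varepsilon^2),$$
where
$$\Psi=\mathbf 1\{\varepsilon\tau<t\}J(\varepsilon\tau,\varepsilon X)-J(0,0).$$

*Step 2: passing to rings.* We have $|X|\le C(1+\tau)(1+\bar E^{1/2})$. Thus
$$|\Psi|\le C\phi_\tau(t)e^{-cE},\qquad\phi_\tau(t)=\varepsilon(1+\tau)+\mathbf 1\{t\le\varepsilon\tau\},$$
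and $\int_0^T\phi_\tau\le C\varepsilon(1+\tau)$. By Lemma 6.1(i), the sets $\Omega_o$ and $\{\tau\le1\}$ contribute $O_1(\varepsilon^2)$.

On the rest, use (4.5) with $\delta=1/\tau$. If $\zeta$ is clean and $\Phi\ne0$, then $\chi=1$, and $(X/\tau,p,p^{\rm in})$ is within $C\delta$ of the ring data $(\xi,p,p^*)$. By the bounds on the second derivatives of $f$, substituting the ring data changes $\Psi$ by at most $C\delta\phi_\tau(t)e^{-cE}$. With (5.2) and Lemma 5.2, the total error in passing to rings is
$$O_1\Big(\varepsilon\int_1^\infty\tau^{-2-\gamma}\,\varepsilon\tau\,d\tau\Big)=O_1(\varepsilon^2).$$

Putting $r=\varepsilon\tau$, we obtain
$$S_1-\varepsilon K(f)=\varepsilon^2\int_\varepsilon^\infty\big[\mathbf 1_{r<t}R_1(r)-R_1(0)\big]\frac{dr}{r^2}+O_1(\varepsilon^2).$$
By (3.5), the integral equals
$$\log_+(t/\varepsilon)\,R_1'(0)-\frac{R_1(0)}{\max(t,\varepsilon)}+O(1).$$
Both $\log_+(t/\varepsilon)-\ell$ and $\max(t,\varepsilon)^{-1}-(t+\varepsilon)^{-1}$ are bounded in $L^1(0,T)$, uniformly in $\varepsilon$. ∎

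## 7. Proof of Theorem 1

By (4.8) and Propositions 5.3 and 6.2, the source in (4.1) is
$$S=\begin{cases}\varepsilon\ell\,\Gamma+O_1(\varepsilon),&d=2,\\[3pt] \varepsilon K(f)+\varepsilon^2\ell\,\Gamma-\dfrac{\varepsilon^2}{t+\varepsilon}R_1(0)+O_1(\varepsilon^2),&d=3.\end{cases}\tag{7.1}$$

The sources and data defining $f_1$ and $f_*$ are continuous and $O(1)$, as are their first $x$-derivatives. For $K(f)$ this follows from Lemma 6.1(i). The fixed point in Lemma 3.1 gives continuous solutions $f_1,f_*=O(1)$. Applying that lemma to differences of translates shows that their increments under $x\mapsto x+y$ are $O(|y|)$. Therefore
$$Q^\varepsilon(f,f)=Q(f,f)+\varepsilon Q'(f,f)+O(\varepsilon^2),$$
$$Q^\varepsilon(f,h)+Q^\varepsilon(h,f)=\mathcal Lh+O(\varepsilon)\qquad(h=f_1,f_*).$$

Let $g$ be the expansion in (a) or (b) without its remainder. The last two identities and (7.1) give
$$Dg=Q^\varepsilon(g,g)+S+O_1(\varepsilon^{d-1}).$$
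In dimension three, differentiating $\log(t+\varepsilon)$ produces the third term of (7.1). All other terms containing this logarithm are $O_1(\varepsilon^2)$.

By (3.6), $g|_{t=0}=F_1(0)+O(\varepsilon^{d-1})$. In dimension three this uses the cancellation of the two logarithmic terms at $t=0$. Thus $h=F_1-g$ solves
$$Dh=Q^\varepsilon(h,F_1)+Q^\varepsilon(g,h)+O_1(\varepsilon^{d-1}),\qquad h|_{t=0}=O(\varepsilon^{d-1}).$$
Lemma 3.1 proves (a) and (b).

For $d=3$ we have $F_1-f=O(\varepsilon)$. Hence $K(F_1)-K(f)=O(\varepsilon)$ by Lemma 6.1(i), and (c) follows from (4.1) and (7.1). ∎

## 8. Proof of Theorem 2

The operators contain terms of both signs. To exclude cancellation, we find a set of velocities that is charged by terms of only one sign.

### 8.1 The logarithm is present

Take $f_0=\varphi(x)h(v)$, with $0\le\varphi,h\in C_c^\infty$ and $\varphi=1$ near the origin. At $(t,x)=(0,0)$ we have $\nabla_xf=0$ and $\partial_tf=Q(h,h)$. There, $-R_1'(0)$ is the sum of the terms obtained from $R_1(0)$ by replacing one factor $h$ with $Q(h,h)$. Each such replacement applies one extra node to a final particle. In both dimensions, therefore,
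$$\Gamma(0,0,0)=\int h^{\otimes(d+1)}\,d\Lambda,$$
where $\Lambda$ is a symmetric, locally finite signed measure on $(\mathbb R^d)^{d+1}$ that does not depend on $h$. By polarization, it suffices to prove $\Lambda\ne0$.

Let $\Sigma$ be the symmetric Borel set of $(d+1)$-tuples such that:

- one of the points is $0$;
- all the points lie in an affine hyperplane, and any $d$ of them span it.

We determine which terms of $\Lambda$ charge $\Sigma$. We may assume $\Phi\ne0$, so that $u\ne0$ and $p_i\ne p_j$.

**Case 1: the top node is real.** Varying $\omega_0$ translates all velocities by $(\omega_0\cdot u)_-\omega_0$. This vector has no atom on $\{\omega_0\cdot u<0\}$. Almost surely no velocity is $0$.

**Case 2: there is a node off the branches.** This occurs only for $d=3$, and includes the extra node in $R_1'(0)$. That node can be varied without changing the rest of the ring. Let $V$ be its parent's velocity.

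If the node is virtual, the child's velocity has a density on $\mathbb R^3$, and avoids the plane of the other three velocities. If it is real, fix one new velocity $V+\Delta$. The second then has a density on $V+\Delta^\perp$. This plane does not contain $V+\Delta$, so it is not the plane of the other three velocities. In either case $\Sigma$ has measure zero.

**Case 3: all nodes are on the branches, and some node $k$ is not a switch.** Vary $Y_k$, which changes only one final velocity. For an idle node this velocity has a density on $\mathbb R^d$, so $\Sigma$ has measure zero.

For a real node, $\Sigma$ can have positive measure only if the other velocities span $V_k+\Delta_k^\perp$. Depending on the term of (2.3), this requires
$$(p_j-p_i)\cdot\Delta_k=0\quad\text{or}\quad(p_j^*-p_i^*)\cdot\Delta_k=0 .$$
By (5.1), the first holds for at most one value of $\theta_k$. The second holds for a null set of $\nu$.

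**Case 4: the top node is virtual and all other nodes are switches.** The $p_l$ are now the velocities of the $d+1$ sides of the ring, and one of them is $0$. By (5.1), they almost surely span a hyperplane. Their unique affine relation is the closing condition: the time averages of the velocity on the two branches agree. All its coefficients are nonzero, so $p\in\Sigma$.

The coefficients of $p_i$ and $p_j$ in this relation have opposite signs. Hence the midpoint $(p_i+p_j)/2$ and the other $d-1$ velocities are affinely independent, and span the same hyperplane. The segment $[p_i^*,p_j^*]$ has this midpoint, and its direction has a density on the sphere. So $p^*\notin\Sigma$ almost surely.

Thus $\Sigma$ is charged only by the second product in (2.3), in Case 4. These terms have positive total variation and all have the sign $(-1)^{d+1}$. Therefore $\Lambda\ne0$, which proves (a). ∎

### 8.2 The ternary operator

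Write $K(h)(0)=\int h^{\otimes3}\,d\Lambda_K$ with $\Lambda_K$ symmetric. For $\eta\ge0$, let $\Sigma_\eta$ be the set of triples in the closed unit ball that contain $0$ and satisfy
$$|(p_2-p_1)\times(p_3-p_1)|\le\eta .$$
The corresponding relative velocities have Lebesgue measure at most $C\eta^2$.

For $(\int h)Q(h,h)$ and for $Q_3$, the relative velocities have a locally bounded density. Indeed, at fixed impact directions the collision maps are linear involutions and the cross sections are locally bounded. The kernels of these operators therefore give $\Sigma_\eta$ mass at most $C\eta^2$. We show that $|\Lambda_K(\Sigma_\eta)|\ge c\eta$ for small $\eta$.

Fix a small $\alpha>0$ and put $r=\alpha/\eta$. By (6.1) and (6.3), the contacts with $\Theta\le2r$ and the overlaps with $\tau\le r$ contribute at most $Cr\eta^2=C\alpha\eta$. By Lemma 6.1, the other overlaps, and the contacts with $\tau\le r$ and $\Theta>2r$, contribute $o(\eta)$.

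It remains to consider the contacts with $\tau>r$, whose measure is $\tau^{-2}\Phi_{1/\tau}\,d\tau\,d\zeta$. Call a term *principal* if it has a virtual top node, a switch, and the velocities $p$. For every other term, the ring velocities almost surely lie outside the closed set $\Sigma_0$:

- a real top node excludes $0$, as in Case 1;
- a real node puts the side velocity off the line through $p_i$ and $p_j$;
- the line through $p_i^*$ and $p_j^*$ has a direction with a density, and passes through $(p_i+p_j)/2$, which differs from the side velocity.

By Lemma 5.2 and dominated convergence, these terms contribute $o(1/r)=o(\eta)$.

The principal terms all have the same sign. In their $\delta$-rings the root keeps velocity $0$, and the cross product is at most $C\delta$ for bounded velocities. Their contribution therefore has absolute value at least
$$c\int_{C/\eta}^\infty\tau^{-2}\,d\tau=c'\eta,$$
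with $c'$ independent of $\alpha$. Choosing $\alpha$ small proves (b). ∎

## References

1. I. Ampatzoglou, N. Pavlović, *Rigorous derivation of a ternary Boltzmann equation for a classical system of particles*, Comm. Math. Phys. 387 (2021).
2. I. Ampatzoglou, N. Pavlović, *Rigorous derivation of a binary-ternary Boltzmann equation for a non ideal gas of hard spheres*, Forum Math. Sigma 13 (2025).
3. I. Ampatzoglou, N. Pavlović, W. Warner, *Derivation of the higher order Boltzmann equation for hard spheres*, preprint.
4. T. Bodineau, I. Gallagher, L. Saint-Raymond, *From hard sphere dynamics to the Stokes–Fourier equations: an $L^2$ analysis of the Boltzmann–Grad limit*, Ann. PDE 3 (2017).
5. T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, *Statistical dynamics of a hard sphere gas: fluctuating Boltzmann equation and large deviations*, Ann. of Math. 198 (2023).
6. N. N. Bogoliubov, *Problems of a dynamical theory in statistical physics* (1946), in Studies in Statistical Mechanics I, North-Holland, 1962.
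7. D. Burago, S. Ferleger, A. Kononenko, *Uniform estimates on the number of collisions in semi-dispersing billiards*, Ann. of Math. 147 (1998).
8. C. Cercignani, R. Illner, M. Pulvirenti, *The Mathematical Theory of Dilute Gases*, Springer, 1994.
9. S. T. Choh, G. E. Uhlenbeck, *The kinetic theory of phenomena in dense gases*, University of Michigan, 1958.
10. Y. Deng, Z. Hani, X. Ma, *Long time derivation of the Boltzmann equation from hard sphere dynamics*, arXiv:2408.07818.
11. Y. Deng, Z. Hani, X. Ma, *Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory*, arXiv:2503.01800.
12. Y. Deng, N. Jiang, Y. Wu, *Long time derivation of the Boltzmann equation from dynamics of short-range potentials*, arXiv:2611.20208.
13. R. Denlinger, *Virial estimates for hard spheres*, arXiv:1605.00607.
14. J. R. Dorfman, E. G. D. Cohen, *Difficulties in the kinetic theory of dense gases*, J. Math. Phys. 8 (1967).
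15. M. H. Ernst, *Bogoliubov Choh Uhlenbeck theory: cradle of modern kinetic theory*, arXiv:cond-mat/9707146.
16. I. Gallagher, L. Saint-Raymond, B. Texier, *From Newton to Boltzmann: Hard Spheres and Short-range Potentials*, EMS, 2014.
17. B. Kamgar-Parsi, J. V. Sengers, *Logarithmic density dependence of the transport properties of gases*, Phys. Rev. Lett. 51 (1983).
18. K. Kawasaki, I. Oppenheim, *Logarithmic term in the density expansion of transport coefficients*, Phys. Rev. 139 (1965).
19. O. E. Lanford, *Time evolution of large classical systems*, Lecture Notes in Physics 38, Springer, 1975.
20. M. Pulvirenti, S. Simonella, *The Boltzmann–Grad limit of a hard sphere system: analysis of the correlation error*, Invent. Math. 207 (2017).
21. J. V. Sengers, *Triple collision contribution to the transport coefficients of a rigid disk gas*, Phys. Fluids 9 (1966).
22. S. Simonella, *Evolution of correlation functions in the hard sphere dynamics*, J. Stat. Phys. 155 (2014).
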